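\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Def}{Def}
\numberwithin{table}{section}

\begin{document}

\title{Calabi-Yau threefolds fibred by general polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a general polarized K3 surface of degree $2d$ is contained in a Calabi-Yau threefold: this happens if and only if $d\le 39$ or $d\in\{41,44,45,47\}$. In each of these $43$ degrees the threefold can be taken to be smooth, projective and of Picard number two. In nine of them, a very general K3 surface lies on only finitely many Calabi-Yau threefolds up to birational equivalence, and all of these have $h^{2,1}=18$.
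\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to decide, for every $d$, whether a general polarized K3 surface of degree $2d$ occurs as a fibre of a Calabi-Yau threefold.

Doran, Harder, Novoseltsev and Thompson \cite{DHNT} studied this problem for the mirrors of these surfaces, which have Picard rank $19$ and are parametrized by the modular curve $X_0(d)^+$. The values they single out for non-rigid threefolds are $d\le 9$ and $d=11$. As they observe, these are also the values for which a general K3 surface of degree $2d$ is anticanonical in a smooth Fano threefold of Picard rank one (see \cite{Bea}). For the same values, Doran, Pioline and Schimannek \cite{DPS} construct Calabi-Yau threefolds of Picard number two fibred by K3 surfaces of degree $2d$.

In Picard rank one the modular curve is replaced by the $19$-dimensional moduli space $\calF_{2d}$ of quasi-polarized K3 surfaces of degree $2d$, and in most degrees no projective model of the general surface is available. Our main result gives a complete answer, which reaches far beyond the Fano range.

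\begin{theorem}\label{thm:main}
For $d\ge1$ the following are equivalent.
\begin{enumerate}
\item A very general K3 surface in $\calF_{2d}$ is contained in a Calabi-Yau threefold.
\item Every K3 surface in some dense Zariski open subset of $\calF_{2d}$ is a fibre of a K3 fibration on a Calabi-Yau threefold of Picard number two.
\item $\calF_{2d}$ is uniruled.
\item $d\le39$ or $d\in\{41,44,45,47\}$.
\end{enumerate}
\end{theorem}

Gritsenko, Hulek and Sankaran \cite{GHS} proved that $\calF_{2d}$ has non-negative Kodaira dimension when (4) fails, so the substance of the theorem is the implication (4)$\Rightarrow$(2). It shows in particular that their list is optimal. Earlier results towards (3) establish the stronger property of unirationality, one genus $g=d+1$ at a time. They cover $g\le13$ and $g=16,18,20$ (classically and by Mukai, see \cite{Muk}), $g=14,22$ \cite{FV1,FV2} and $g=21$ \cite{Meng}; see also \cite{Kar} for $g=33$.

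Our second result, Theorem \ref{thm:finite}, concerns
\[d\in\{30,34,36,37,38,39,44,45,47\}.\]
In these degrees a very general K3 surface determines the Calabi-Yau threefold containing it, up to birational equivalence and finitely many choices. The threefolds we construct then have $(h^{1,1},h^{2,1})=(2,18)$.

The construction starts from a K3 surface $S$ of Picard rank $5$ which is an anticanonical divisor of the quadric threefold in two different ways. In each embedding we move $S$ in a pencil that preserves a lattice of rank $3$. The two lattices meet in the span of a class of degree $2d$, and only this class survives when the union of the two pencils is smoothed. The main difficulty is to show that the fibres of the smoothings fill $\calF_{2d}$. This reduces to a transversality statement, which we prove by letting $S$ acquire two nodes.

The smoothing technique is due to Kawamata and Namikawa \cite{KN}. Its use for two components goes under the name of Tyurin degenerations \cite{Lee,DHT,HS}. Gluing two pencils along a K3 surface of larger Picard rank is also familiar from twisted connected sums \cite{CHNP,CN}.

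\subsection{Structure of the paper}
Section \ref{sec:bound} contains the restrictions on $d$ and the finiteness theorem. In Section \ref{sec:pencils} we study three kinds of pencils on the quadric and prove the transversality statement (Proposition \ref{prop:trans}). In Section \ref{sec:construct} we reduce Theorem \ref{thm:main} to the existence of a suitable lattice (Theorem \ref{thm:glue}), and then write down such a lattice in each degree.

\begin{remark}
We work over $\CC$. A \emph{Calabi-Yau threefold} is a smooth projective threefold $X$ with $K_X\sim0$ and $H^1(X,\calO_X)=0$. Lattices are even, a \emph{hyperbolic} lattice has signature $(1,r)$, and a \emph{root} in such a lattice is a vector of square $-2$. Standard facts on K3 surfaces, including the Torelli theorem, are taken from \cite{Huy}, and those on minimal models from \cite{KM}.
\end{remark}

\section{Restrictions on the degree}\label{sec:bound}

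Let $X$ be a compact complex threefold with $H^1(\calO_X)=0$, and let $S\subset X$ be a K3 surface with trivial normal bundle. The last condition is automatic if $K_X\sim0$. Restricting $\calO_X(S)$ to $S$ shows that $|S|$ is a pencil without base points, so $S$ is a fibre of a morphism $X\to\PP^1$. Since $H^1(\calO_S)=0$, the surface $S$ follows every small deformation of $X$ (see \cite{Kod} and \cite[Section 2.5]{DHNT}).

Suppose that $X$ is Calabi-Yau and $\Pic(S)=\ZZ h$ with $h^2=2d$. An ample class on $X$ polarizes the fibres, giving a map $g\colon\PP^1\dashrightarrow\calF_{2d}$, the \emph{generalized functional invariant} of \cite{DHNT}. If $d\ge2$ then $S$ has no non-trivial automorphisms, so $X$ is birational to the pull-back of the universal surface by $g$.

\begin{proposition}\label{prop:necessary}
In Theorem \ref{thm:main} we have \textup{(2)}$\Rightarrow$\textup{(1)}$\Rightarrow$\textup{(3)}$\Rightarrow$\textup{(4)}.
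\end{proposition}
\begin{proof}
The first implication is clear. For the second we may assume $d\ge2$, as $\calF_2$ is unirational. The map $g$ is not constant, because $X$ is not birational to $S\times\PP^1$. Hence a rational curve passes through a very general point of $\calF_{2d}$. Finally, \cite[Theorem 1]{GHS} states that $\calF_{2d}$ has non-negative Kodaira dimension if $d\ge40$ and $d\ne41,44,45,47$.
\end{proof}

In some degrees, modular forms also prevent the threefold from moving.

\begin{theorem}\label{thm:finite}
Let $d\in\{30,34,36,37,38,39,44,45,47\}$. A very general K3 surface in $\calF_{2d}$ lies on only finitely many Calabi-Yau threefolds up to birational equivalence, and each of them has $h^{2,1}=18$.
\end{theorem}
\begin{proof}
Let $\varpi_i$ be the fundamental weights of the positive definite lattice $E_8$, numbered as in Bourbaki. For the listed values of $d$, in order, the vectors
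\begin{gather*}
\varpi_4+\varpi_7,\quad \varpi_3+\varpi_6+\varpi_8,\quad \varpi_1+\varpi_4+\varpi_8,\\
\varpi_1+\varpi_5+\varpi_7,\quad \varpi_2+\varpi_3+\varpi_7,\quad \varpi_4+\varpi_6,\\
\varpi_3+\varpi_6+\varpi_7,\quad \varpi_2+\varpi_5+\varpi_7,\quad \varpi_1+\varpi_4+2\varpi_8
\end{gather*}
have norm $2d$. Each is orthogonal to exactly $16$ roots of $E_8$, forming $2A_2+2A_1$ or $A_3+2A_1$. The corresponding quasi-pull-back of the Borcherds form is a non-zero cusp form of weight $12+8=20$ and character $\det$ \cite[Section 6]{GHS}. Ma \cite{Ma} identifies such cusp forms with the holomorphic $21$-forms on a smooth projective model of the universal K3 surface. Let $\eta$ be the resulting form.

K3 fibrations on Calabi-Yau threefolds form a bounded family \cite[Section 8]{EFGMS}. It is therefore enough to treat one family $\calX\to\PP^1\times T$, with $T$ smooth and irreducible, for which $g\colon\PP^1\times T\dashrightarrow\calF_{2d}$ is dominant. By Noetherian induction we may shrink $T$.

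Let $T'\subset T$ be an $18$-dimensional germ through $t$, with tangent basis $v_1,\dots,v_{18}$. The pull-back of $\eta$ is a holomorphic section of the canonical bundle of $\calX|_{T'}$. This bundle is trivial along $X_t$, so the section is constant there. After shrinking $T$, the constant is non-zero for a suitable $T'$. This has two consequences.

First, as functions of $y\in\PP^1$, the Jacobians $dg(\partial_y)\wedge dg(v_1)\wedge\dots\wedge dg(v_{18})$ for different $T'$ are constant multiples of a single one. So the kernel of the map from $T_tT$ to the normal space of the curve $g_t(\PP^1)$ at a general point $g_t(y)$ does not depend on $y$. The image curves therefore form an $18$-dimensional family, and finitely many of them pass through a general point of $\calF_{2d}$.

Second, $g_t$ is unramified at any $y$ for which $g_t(y)$ is a surface of Picard rank one. Indeed, near $y$ the pull-back of the universal surface is a relatively minimal model admitting no flop, so it coincides with $X_t$. Ramification at $y$ would then force our section to vanish.

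Fix an image curve $C$ through a very general point. All but countably many of its points have Picard rank one. Hence the branch points of the covers $g_t$ of the normalization of $C$ cannot move, and only finitely many covers occur. Since the cover determines $X_t$ birationally, the first assertion follows.

Now let $X$ contain a very general surface. The fibres of the deformations of $X$ dominate $\calF_{2d}$, so $h^{2,1}(X)\ge18$. If the inequality were strict, a very general surface would lie on a positive-dimensional family of deformations of $X$. By local Torelli these have uncountably many distinct rational Hodge structures on $H^3$. This Hodge structure is a birational invariant of Calabi-Yau threefolds \cite{Kol}, which contradicts the first assertion.
\end{proof}

\section{Pencils of K3 surfaces on the quadric threefold}\label{sec:pencils}

\subsection{Three lattices of rank three}
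For $n\in\{242,218,234\}$, let $N_n$ be the lattice with basis $H,\Gamma_1,\Gamma_2$, where $H^2=6$, $\Gamma_1^2=\Gamma_2^2=-2$, and the other products are given in Table \ref{tab:N}. We write
\[E=\Gamma_0=3H-\Gamma_1-\Gamma_2,\qquad e_i=H\cdot\Gamma_i.\]
Each $N_n$ is hyperbolic of determinant $n$, and $E^2=0$.

\begin{table}[ht]
\begin{tabular}{|c|ccc|ccc|}
\hline
$n$&$e_0$&$e_1$&$e_2$&$\Gamma_1\cdot\Gamma_2$&$E\cdot\Gamma_1$&$E\cdot\Gamma_2$\\ \hline
$242$&$7$&$5$&$6$&$8$&$9$&$12$\\
$218$&$8$&$4$&$6$&$5$&$9$&$15$\\
$234$&$6$&$6$&$6$&$11$&$9$&$9$\\ \hline
\end{tabular}
\caption{The lattices $N_n$.}\label{tab:N}
\end{table}

\begin{lemma}\label{lem:genus}
Let $(n,p)=(242,11)$ or $(218,109)$. Let $N$ be a hyperbolic lattice of rank $3$ and determinant $n$. Suppose that $N$ has a primitive sublattice of rank $2$ and determinant $-\Delta$, where $\Delta$ is a non-zero square modulo $p$. Then $N\cong N_n$.
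\end{lemma}
\begin{proof}
A primitive vector of $N^*$ orthogonal to the sublattice has square $-\Delta/n$. So the $p$-part of the discriminant form is cyclic, and its isomorphism class is determined. The $2$-part has order $2$, and is then fixed by Milgram's formula. An indefinite lattice of rank $3$ with cyclic discriminant group is determined by its signature and discriminant form \cite[Corollary 1.13.3]{Nik}. Finally, $N_n$ satisfies the hypothesis, with sublattice $\langle H,E\rangle$.
\end{proof}

Let $N=N_n$ be a primitive sublattice of a hyperbolic lattice $P$. For $x\in P$, let $x_N$ be the orthogonal projection of $x$ to $N\otimes\QQ$, and set
\[W(x)=x_N^2-x^2.\]
This is a positive definite quadratic form on $P/N$. Write $e=x\cdot H$ and $j_i=x\cdot\Gamma_i$, so that $j_0+j_1+j_2=3e$. Inverting the Gram matrices gives
\begin{equation}\label{eq:proj}
\begin{aligned}
-242\,x_N^2&=60e^2-116ej_1-104ej_2+48j_1^2+36j_1j_2+37j_2^2,\\
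-218\,x_N^2&=21e^2-76ej_1-64ej_2+48j_1^2+12j_1j_2+28j_2^2,\\
-234\,x_N^2&=117e^2-156ej_1-156ej_2+48j_1^2+60j_1j_2+48j_2^2
\end{aligned}
\end{equation}
in the three cases.

\begin{defn}
A vector $x\in P$ is an \emph{obstruction} if either
\begin{itemize}
\item $x^2=0$ and $1\le e\le3$, or
\item $x^2=-2$, and for some $i\in\{0,1,2\}$ we have $j_i<0\le e<e_i$.
\end{itemize}
\end{defn}

In particular, a root orthogonal to $H$ is an obstruction unless it is orthogonal to all of $N$.

\begin{lemma}\label{lem:obs}
Every obstruction $x$ satisfies $0<W(x)<2$. Suppose in addition that $W(x)>\frac43$.
\begin{enumerate}
\item If $n=242$ or $218$, then $nW(x)$ appears in Table \ref{tab:obs}.
\item If $n=234$, $e\equiv\pm1\pmod6$ and $j_0\equiv0\pmod3$, then $nW(x)=315$.
\end{enumerate}
\end{lemma}

\begin{table}[ht]
\small
\begin{tabular}{|l|l|l|}
\hline
$x^2$, $e$&$n=242$&$n=218$\\ \hline
$0$, $3$&$351,332$&$327,299$\\
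$-2$, $0$&$447,436,435,363,360,336,327$&$408,388,372,348,324,300$\\
$-2$, $1$&$395,392,387,380,363,347$&$363,347,343,339,331,323,307,291$\\
$-2$, $2$&$371,363,348,343$&$332,320,312,296$\\
$-2$, $3$&$363$&$315$\\ \hline
\end{tabular}
\caption{Values of $nW$ on obstructions with $W>\frac43$.}\label{tab:obs}
\end{table}

\begin{proof}
We first show that $x\notin N$. Consider the positive definite binary form $\Delta(y)=(y\cdot H)^2-6y^2$ on $N/\ZZ H$. The classes $\Gamma_0,\Gamma_1,\Gamma_2$ sum to zero and have pairwise negative products for this form. Their values are $(49,37,48)$, $(64,28,48)$ and $(36,48,48)$ in the three cases, and up to sign they are the three shortest non-zero vectors. An obstruction in $N$ would have $0<\Delta(x)\le(e_0-1)^2+12$, and this bound is $48$, $61$ and $37$ respectively. So $x\equiv\pm\Gamma_i$ modulo $H$. Comparing $\Delta(x)=e^2+12$ with the values above leaves only $\Gamma_1$, $\Gamma_2$ and $2H-\Gamma_2$. None of these is an obstruction. Hence $W(x)>0$.

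If $x^2=0$, then $W(x)=x_N^2\le e^2/6\le\frac32$, and $W(x)>\frac43$ forces $e=3$.

If $x$ is a root with $j_i<0$, projection to the span of $H$ and $\Gamma_i$ gives
\[W(x)-2=x_N^2\le\frac{-\Gamma_i^2e^2+2ee_ij_i-6j_i^2}{e_i^2-6\Gamma_i^2}<0.\]
When $e\ge1$, the fraction exceeds $-\frac23$ only if $j_i=-1$, and for $i=0$ only if also $e\le2$. For $i=1,2$ we may then replace $x$ by the obstruction $\Gamma_i-x$, which has the same value of $W$. So we may assume that either $e=0$, or $j_i=-1$ and $1\le e\le e_i/2$.

For fixed $e$, the expressions \eqref{eq:proj} have positive definite quadratic part in $(j_1,j_2)$. Listing the finitely many solutions of $W(x)>\frac43$ gives Table \ref{tab:obs}. In (2), the congruences survive the replacement above, so by symmetry we may take $e=1$, $j_1=-1$ and $j_2\equiv1\pmod3$. Then $234\,W(x)=147+216j_2-48j_2^2$, which exceeds $312$ only for $j_2=1$.
\end{proof}

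\subsection{The pencils}

\begin{lemma}\label{lem:model}
Let $S$ be a K3 surface such that $\Pic(S)$ contains $N$ primitively and has no obstructions, and suppose that $H$ is nef. Then $|H|$ contracts the $(-2)$-curves orthogonal to $H$, and maps $S$ onto a cubic section $\bar S$ of a smooth quadric $Q\subset\PP^4$. The classes $\Gamma_1,\Gamma_2$ are represented by smooth rational curves disjoint from the contracted curves, and $|E|$ is an elliptic pencil.
\end{lemma}
\begin{proof}
There is no isotropic class of degree $1$ or $2$, so by \cite{SD} the contraction $\bar S$ is a complete intersection of a quadric $Q$ and a cubic. If $Q$ were singular, its planes would give $H\sim L_1+L_2+R$, with $L_i$ non-zero and mobile and $R\ge0$. One of the $L_i$ would have degree at most $3$, hence square $0$ by the Hodge index theorem. This is an obstruction.

Each $\Gamma_i$ is effective. Let $x$ be an irreducible curve with $x\cdot\Gamma_i<0$. Then $x$ is a root and $y=\Gamma_i-x$ is effective or zero. As $x$ is not an obstruction, $y\cdot H=0$. So $y$ is a sum of contracted curves, and is orthogonal to $N$. For $i=0$ this gives $x\cdot E=0$, a contradiction, so $E$ is nef. It is also primitive, and thus defines an elliptic pencil. For $i=1,2$ it gives $-2=x^2=-2+y^2$, so $y=0$ and $\Gamma_i$ is irreducible.
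\end{proof}

Assume now that $H$ is ample, and put $P=\Pic(S)$. Let $F$ be the cubic equation of $S$ in $Q$, and let $\sigma$ be a section on $S$ with divisor $\Gamma_1+\Gamma_2$. For $s\in H^0(S,E)$, choose a cubic $G_s$ restricting to $s\sigma$. Let $\omega_u$ be the period of the surface $\{F+uG_s=0\}$, with $\omega_0$ fixed once and for all. The classes in $N$ remain algebraic in this pencil, so we obtain a linear map
\[\kappa\colon H^0(S,E)\longrightarrow\Hom(P/N,\CC),\qquad\kappa(s)(x)=\frac{d}{du}(\omega_u\cdot x)\Big|_{u=0}.\]

\subsection{Transversality}
When $P$ has rank $5$, both sides are two-dimensional. We now give conditions under which $\kappa$ is an isomorphism. Recall that a basis $x_1,x_2$ of $P/N$ is \emph{reduced} if $W(x_1)\le W(x_2)\le W(x_1\pm x_2)$.

\begin{defn}\label{def:adm}
A hyperbolic lattice $P$ of rank $5$ containing $N$ primitively is \emph{admissible for $N$} if
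\begin{enumerate}
\item[(A1)] $P$ contains no obstruction and no root orthogonal to $N$;
\item[(A2)] $P/N$ has a reduced basis $x_1,x_2$ with $W(x_1)>\frac43$ and $W(x_1\pm x_2)\ge2$;
\item[(A3)] no root orthogonal to $E$ is congruent to $x_1\pm x_2$ modulo $N$.
\end{enumerate}
\end{defn}

A root $x$ orthogonal to $E$ has $x_N^2\le0$, and so $W(x)\le2$. Thus (A3) is automatic when $W(x_1\pm x_2)>2$.

Up to isometry, a hyperbolic lattice of rank at most $7$ has a unique primitive embedding in the K3 lattice \cite[Theorem 1.14.4]{Nik}. We write $\Omega_P$ for the set of periods orthogonal to $P$.

\begin{proposition}\label{prop:trans}
Let $P$ be admissible for $N$. Let $S$ be a marked K3 surface with very general period in $\Omega_P$, on which $H$ is ample. Then $\kappa$ is an isomorphism.
\end{proposition}
\begin{proof}
\emph{Step 1: adding two roots.} Lift $x_1,x_2$ to $P$. Define $P^+=P+\ZZ\delta_1+\ZZ\delta_2$, of rank $7$, by declaring that $\delta_1,\delta_2$ are orthogonal roots, both orthogonal to $N$, and that $\delta_i\cdot x_j$ is $1$ for $i=j$ and $0$ otherwise. On $m_1x_1+m_2x_2+k_1\delta_1+k_2\delta_2$, the form $W$ extends as
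\[W^+=W(m)+2\sum_ik_i(k_i-m_i)=W(m)-\tfrac12\sum_im_i^2+\tfrac12\sum_i(2k_i-m_i)^2,\]
where $W(m)=W(m_1x_1+m_2x_2)$. By (A2), $W(m)>\frac43(m_1^2-|m_1m_2|+m_2^2)$ for $m\ne0$. Hence
\[W^+>\tfrac16(m_1^2+m_2^2)+\tfrac23(|m_1|-|m_2|)^2+\tfrac12\#\{i:m_i\text{ is odd}\}\]
for $m\ne0$, and it follows that $P^+$ is hyperbolic. If some $|m_i|\ge2$, the right side is at least $2$ unless $|m_1|=|m_2|=2$. In that case $W^+\ge4W(x_1\pm x_2)-4\ge4$.

So a vector of $P^+\setminus N$ with $W^+\le2$ is of one of two kinds. Either it is congruent to some $\pm\delta_i$ modulo $N$, and $W^+=2$. Or it has $|m_i|\le1$ and $k_i\in\{0,m_i\}$ for both $i$, and then it is obtained from a vector of $P$ by reflections in the $\delta_i$. These reflections fix $N$. By Lemma \ref{lem:obs} and (A1), the lattice $P^+$ has no obstructions, and its only roots orthogonal to $H$ are $\pm\delta_1,\pm\delta_2$.

Choose a K3 surface $S_0$ with Picard lattice $P^+$, on which $H$ is nef and the $\delta_i$ are effective. By Lemma \ref{lem:model}, the surface $\bar S_0\subset Q$ has exactly two nodes $p_1,p_2$, and they do not lie on $\Gamma_1\cup\Gamma_2$.

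\emph{Step 2: the curves $\delta_1,\delta_2$ lie in different fibres of $|E|$.} No root of $N$ is orthogonal to $E$. Otherwise we would have $n=2c^2$, where $E\cdot N=c\ZZ$, whereas $c\le3$. By Step 1 and (A3), every root of $P^+$ orthogonal to $E$ therefore lies in exactly one of the groups $N+\ZZ x_i+\ZZ\delta_i$, for $i=1,2$. If $\delta_1$ and $\delta_2$ were in the same fibre, that fibre would have two intersecting components $r_1,r_2$, one from each group. Then $r_1+r_2$ would be either $E$ or a root orthogonal to $E$. Both are impossible, as $r_1+r_2$ lies in neither group.

Let $s_1,s_2$ be a basis of $H^0(S_0,E)$, and let $G_1,G_2$ be cubics restricting to $s_1\sigma,s_2\sigma$. We conclude that the matrix $(G_i(p_j))$ is invertible.

\emph{Step 3: the local computation.} Let $T\subset\Def(S_0)$ be the locus where $P$ stays algebraic. The line bundles above have no higher cohomology, so their sections extend over $T$. We obtain a flat deformation
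\[\{F_t+u_1G_{1,t}+u_2G_{2,t}=0\}\subset Q_t\]
of $\bar S_0$, parametrized by small $(t,u)\in T\times\CC^2$.

By \cite{BW}, $\Def(\bar S_0)$ is the quotient of $\Def(S_0)$ by the reflections in $\delta_1$ and $\delta_2$. Normalize the period $\omega$ by $\omega\cdot v=1$, for a fixed vector $v$ orthogonal to $P^+$. Then $\tau_j=(\omega\cdot\delta_j)^2$ is, up to a unit, the smoothing parameter of the node $p_j$. In our family, therefore, $\partial\tau_j/\partial u_i=c_jG_i(p_j)$ at the origin, with $c_j\ne0$.

Consider the functions
\[\Psi_j=(\omega\cdot x_j)\bigl(\omega\cdot(x_j+\delta_j)\bigr)=\alpha_j^2-\tfrac14\tau_j,\qquad\alpha_j=\omega\cdot(x_j+\tfrac12\delta_j).\]
Each $\alpha_j$ is invariant under both reflections, so it is a holomorphic function on $\Def(\bar S_0)$, and it vanishes at the origin. Thus $d\Psi_j=-\frac14d\tau_j$ there. By Step 2, the matrix $(\partial\Psi_j/\partial u_i)$ is invertible at $(0,0)$, and hence at $(t,0)$ for small $t$.

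For very general $t\in T$, the surface $S_t$ has Picard lattice $P$. There $\omega\cdot x_j=0$ and $\omega\cdot\delta_j\ne0$, so
\[\frac{\partial\Psi_j}{\partial u_i}(t,0)=(\omega\cdot\delta_j)\,\kappa(s_i)(x_j).\]
Thus $\kappa$ is an isomorphism for $S_t$.

Finally, $\kappa$ varies holomorphically on the complement of a locally finite union of hypersurfaces in $\Omega_P$, namely those where an obstruction or a root orthogonal to $H$ becomes algebraic. This complement has two connected components, which are exchanged by complex conjugation. The proposition follows.
\end{proof}

The next statement puts the pencils in the form needed for gluing.

\begin{proposition}\label{prop:block}
Let $P$ be admissible for $N$, and let $h\in N$ be a vector of positive square that is orthogonal to no root of $P$. Let $S$ be a marked K3 surface with very general period in $\Omega_P$, on which $h$ is ample. Then for very general $\xi\in\Hom(P/N,\CC)$ there is a smooth projective rational threefold $Z$, with a morphism $Z\to\PP^1$ whose fibre over $0$ is $S$, such that
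\begin{enumerate}
\item $-K_Z\sim S$ and $b_2(Z)=4$;
\item the image of $H^2(Z,\ZZ)\to H^2(S,\ZZ)$ is $N$;
\item the derivative at $0$ of the period of the fibres restricts to $\xi$ on $P$.
\end{enumerate}
\end{proposition}
\begin{proof}
The isometry $-1$ and the reflections in roots of $N$ extend to $P$. Using them to change the identification $N\cong N_n$, we may assume that $h$ and $H$ lie in the same Weyl chamber of $N$.

Let $S_1$ be the marked surface with the same period as $S$ on which $H$ is ample, and let $s=\kappa^{-1}(\xi)$. Blow up $Q$ successively along $\Gamma_1$, $\Gamma_2$ and the smooth elliptic curve $\{s=0\}$. At each step the strict transform of $S_1$ is anticanonical and isomorphic to $S_1$, and at the end its normal bundle is trivial. The resulting threefold $Z_1$ is fibred by the pencil $F+uG_s$, and satisfies (1)--(3) with $S_1$ in place of $S$. It remains to make $h$ ample on the fibre over $0$.

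As $\xi$ is injective on $P/N$, a very general fibre has Picard lattice $N$. So $h$ is ample on the generic fibre, and some multiple of it extends to a relatively movable divisor on $Z_1$. A finite sequence of flops over $\PP^1$ makes this divisor relatively nef. The result $Z$ is smooth and projective \cite{Kol}, and agrees with $Z_1$ away from finitely many fibres.

Let $S_2$ be the fibre of $Z$ over $0$. The pair $(Z,S_2)$ is crepant to $(Z_1,S_1)$ and isomorphic to it in codimension one. It is therefore purely log terminal, and $S_2$ has at worst rational double points. Since $Z$ is smooth, such a point would give non-trivial monodromy around $0$, acting as a Coxeter element on its vanishing cycles. But the monodromy is that of $Z_1$, which is trivial. So $S_2$ is smooth.

With the marking given by parallel transport, $S_2$ has the same period as $S$. The class $h$ is nef on it, hence ample. By the Torelli theorem $S_2\cong S$ as marked surfaces. Properties (1)--(3) are unaffected by the flops.
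\end{proof}

\section{Constructing the threefolds}\label{sec:construct}

\subsection{Gluing two pencils}

\begin{theorem}\label{thm:glue}
Let $P$ be a hyperbolic lattice with basis $h,a,b,a',b'$, where $h^2=2d>0$ and no root is orthogonal to $h$. Suppose that
\[N=\langle h,a,b\rangle\quad\text{and}\quad N'=\langle h,a',b'\rangle\]
can be identified with lattices from Table \ref{tab:N} in such a way that $P$ is admissible for both. Then statement \textup{(2)} of Theorem \ref{thm:main} holds for $d$.
\end{theorem}
\begin{proof}
Let $\Sigma\subset\calF_{2d}$ be the set of polarized surfaces that lie on a Calabi-Yau threefold of Picard number two, in such a way that some ample class restricts to a multiple of the polarization. There are countably many Hilbert schemes, so $\Sigma$ is a countable union of constructible sets. We must show that one of them is dense. Suppose not. Then there are countably many non-zero modular forms $\phi_\nu$ whose zero sets cover both $\Sigma$ and the locus of Picard rank at least $2$.

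\emph{Step 1: choosing the pencils.} In a small ball in the period domain of $h^\perp$, the submanifold $\Omega_P$ is cut out by the periods of $a,b,a',b'$. Its normal space is
\[\Hom(P/\ZZ h,\CC)=\Hom(P/N,\CC)\oplus\Hom(P/N',\CC).\]
Expand each $\phi_\nu$ in these four coordinates, and let $\psi_\nu$ be its non-zero homogeneous part of lowest degree. The coefficients of $\psi_\nu$ are functions on $\Omega_P$.

Choose $S$ with very general period in $\Omega_P$ and with $h$ ample. At this period, every $\psi_\nu$ is a non-zero polynomial on the normal space. Choose very general vectors $\xi,\xi'$ in the two summands, so that $\psi_\nu(\xi+\xi')\ne0$ for all $\nu$. Proposition \ref{prop:block} provides threefolds $Z$ and $Z'$ containing $S$.

\emph{Step 2: smoothing the union.} Let $X_0=Z\cup_SZ'$. Its dualizing sheaf is trivial, and both normal bundles of $S$ are trivial. The components are rational, so the sequence
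\[0\to\calO_{X_0}\to\calO_Z\oplus\calO_{Z'}\to\calO_S\to0\]
gives $H^1(\calO_{X_0})=H^2(\calO_{X_0})=0$. These are the hypotheses of \cite[Theorem 4.2]{KN}, for which it suffices that the components be projective \cite[Section 2]{HS}. Hence $X_0$ is the central fibre of a proper family over a disc, with smooth total space $\calX$ and smooth fibres $X_t$ for $t\ne0$. These have trivial canonical bundle and $H^1(\calO_{X_t})=H^2(\calO_{X_t})=0$.

The class $h$ extends to both components, hence to an integral class on $X_0$ and on $\calX$. Its restriction to each $X_t$ is the class of a line bundle.

Topologically, $X_t$ is the union of $Z\setminus S$ and $Z'\setminus S$ along the product of $S$ with an annulus. With rational coefficients, $H^1(Z\setminus S)=0$ and $H^2(Z\setminus S)\cong N\otimes\QQ$, and similarly for $Z'$. The Mayer--Vietoris sequence gives
\[b_2(X_t)=1+\operatorname{rank}(N\cap N')=2.\]

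The normal bundle of $S$ in $\calX$ is $\calO_S^{\oplus2}$. By \cite{Kod}, $S$ moves in a smooth two-parameter family that fills a neighbourhood of $S$ in $\calX$. Each member is compact and connected, so it lies in a single fibre of $\calX$, and it is polarized by $h$. This family contains the germs of both pencils. It therefore contains an arc whose derivative normal to $\Omega_P$ is $\xi+\xi'$, and no $\phi_\nu$ vanishes identically on that arc.

Consequently some $X_t$ with $t\ne0$ contains a K3 surface at which no $\phi_\nu$ vanishes. This surface is a fibre of a morphism $X_t\to\PP^1$, and the very general fibre has the same property.

\emph{Step 3: a smooth projective model.} As $h$ is ample on a fibre, $X_t$ is Moishezon. Take a smooth projective modification of $X_t$, and let $Y\to\PP^1$ be a relatively minimal model of it. The general fibres of $Y$ and $X_t$ agree. The divisor of the holomorphic $3$-form on $Y$ is effective, vertical and relatively nef, so it is a rational combination of whole fibres. It must be zero, because the Kodaira dimension is $0$.

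Thus $Y$ is a projective, $\QQ$-factorial, terminal threefold with $K_Y\sim0$ and $H^1(\calO_Y)=H^2(\calO_Y)=0$. On a common resolution of $Y$ and $X_t$, the divisors exceptional over either one are exactly the zeros of the $3$-form. So $Y$ and $X_t$ are isomorphic in codimension one, and $b_2(Y)=\rho(Y)=2$.

The singularities of $Y$ are isolated rational hypersurface singularities. A $\QQ$-factorial threefold of this kind can be deformed to a smooth Calabi-Yau threefold \cite[Theorem 1.3]{NS}. The deformation is projective since $H^2(\calO_Y)=0$, and it preserves $b_2$ since the Milnor fibres are $2$-connected.

A very general fibre of $Y$ lies in the smooth locus, and no $\phi_\nu$ vanishes at it. In particular it has Picard rank one, so an ample class of $Y$ restricts to a multiple of $h$. This fibre deforms with $Y$. A very general such deformation is a point of $\Sigma$ at which no $\phi_\nu$ vanishes, which is a contradiction.
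\end{proof}

\subsection{A lattice for each degree}
We specify $P$ by the degrees $h\cdot(a,b,a',b')$ together with the bilinear form
\[q(x,y)=(h\cdot x)(h\cdot y)-2d\,(x\cdot y)\]
on $P/\ZZ h$. These data determine all products $x\cdot y$. We write $q(x)=q(x,x)$. In each of our examples, the matrix of $q$ in the basis $a,b,a',b'$ is
\[\begin{pmatrix}A&B\\B&A\end{pmatrix}\]
for symmetric $2\times2$ matrices $A$ and $B$. It follows that
\begin{equation}\label{eq:schur}
\det N=\det N'=\frac{\det A}{2d},\qquad W=\frac{A-BA^{-1}B}{2d}.
\end{equation}
The second formula gives both the form on $P/N$ in the basis $a',b'$ and the form on $P/N'$ in the basis $a,b$.

The data are in Table \ref{tab:P}, where $[r,s,t]$ stands for $\left(\begin{smallmatrix}r&s\\s&t\end{smallmatrix}\right)$. The row marked $*$ covers all $d\le39$ other than $38$. In that row $w=968-16d-4f^2$, and $f$ is given by
\[\begin{array}{c|ccccccccccc}
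d\bmod11&0&1&2&3&4&5&6&7&8&9&10\\ \hline
f&2&1&1&2&3&4&1&3&2&1&3
\end{array}\]
With this choice, $4d+f^2$ is always a non-zero square modulo $11$.

\begin{table}[ht]
\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$d$&$h\cdot(a,b,a',b')$&$A$&$B$&$n$&$nW$ on $a',\,b',\,a'-b'$\\ \hline
$*$&$11,f,11,f$&$[121,11f,4d+f^2]$&$[121-4d,11f,f^2]$&$242$&$w,\,484,\,w+484-88f$\\
$38$&$11,5,11,5$&$[121,55,177]$&$[-31,-21,25]$&$242$&$359,\,527,\,560$\\
$41$&$31,2,31,2$&$[141,62,168]$&$[-23,-20,4]$&$242$&$403,\,484,\,535$\\
$44$&$18,-1,26,23$&$[148,70,177]$&$[-60,-26,-23]$&$242$&$340,\,472,\,484$\\
$45$&$26,35,26,35$&$[136,10,145]$&$[-44,10,-35]$&$218$&$292,\,328,\,540$\\
$47$&$23,27,23,27$&$[153,57,165]$&$[-35,-37,-23]$&$234$&$351,\,387,\,504$\\ \hline
\end{tabular}
\caption{The lattices $P$. The last two columns follow from \eqref{eq:schur}, with $n=\det N$.}\label{tab:P}
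\end{table}

\begin{proposition}\label{prop:lattices}
The lattices in Table \ref{tab:P} satisfy the hypotheses of Theorem \ref{thm:glue}.
\end{proposition}
\begin{proof}
In each row, $(h\cdot x)(h\cdot y)-q(x,y)$ is divisible by $2d$ for all basis vectors $x,y$, and by $4d$ when $x=y$. So $P$ is an even lattice.

\emph{Short vectors.} In row $*$ we have $w>484$ for $d\le26$, and the remaining values are
\[\begin{array}{c|cccccccccccc}
d&27&28&29&30&31&32&33&34&35&36&37&39\\ \hline
w&472&516&468&472&468&420&424&420&404&376&340&340
\end{array}\]
In particular $88f<\min(w,484)$. So in every row of Table \ref{tab:P}, the third value of $W$ lies between the larger of the first two and their sum. Hence $W$ is positive definite, $P$ is hyperbolic, and $a',b'$ is a reduced basis in some order.

The first two values of $W$ exceed $\frac43$ and the third is at least $2$, which gives (A2). The only non-zero classes that can have $W\le2$ are $\pm a'$ and $\pm b'$, together with $\pm(a'-b')$ when $d=44$. The same holds for $P/N'$.

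\emph{Roots orthogonal to $h$.} Such a root has $W\le2$ with respect to both $N$ and $N'$. Modulo $h$ it is therefore a sum $x+x'$, where $x$ and $x'$ are zero or among the classes just listed. It must satisfy
\[q(x+x')=4d,\qquad h\cdot(x+x')\equiv0\pmod{2d}.\]
In row $*$, the non-zero values of $q(x+x')$ are
\[121,\quad4d+f^2,\quad4d+(11\pm f)^2,\quad484-8d,\quad8d,\quad8d+4f^2,\]
and none equals $4d$. For $d=44$, no non-zero $x+x'$ satisfies the congruence. In the other rows only $\pm(a-a')$ and $\pm(b-b')$ do, and these have $q=8d$. So no root is orthogonal to $h$, and hence none is orthogonal to $N$ or $N'$.

\emph{Condition \textup{(A1)} for $d\ne47$.} The sublattice $\langle h,b\rangle$ has determinant $-q(b)$. The number $q(b)=q(b')$ is a non-zero square modulo $11$ when $n=242$, and modulo $109$ when $n=218$. So $N\cong N'\cong N_n$ by Lemma \ref{lem:genus}. The non-zero values of $nW$ below $2n$ are among
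\[472,\ 468,\ 424,\ 420,\ 404,\ 403,\ 376,\ 359,\ 340\]
for $n=242$, and are $328$ and $292$ for $n=218$. None appears in the corresponding column of Table \ref{tab:obs}. By Lemma \ref{lem:obs} there are no obstructions.

\emph{Condition \textup{(A1)} for $d=47$.} Exchanging $(a,b)$ with $(a',b')$ is an isometry of $P$, so it suffices to treat $N$. Here
\[a^2=4,\quad a\cdot b=b^2=6,\quad a\cdot a'=6,\quad a\cdot b'=a'\cdot b=7,\quad b\cdot b'=8.\]
The vectors
\[H=6h+15a-23b,\qquad\Gamma_1=7h+14a-25b,\qquad\Gamma_2=2a-b\]
have the Gram matrix of $N_{234}$, so they form a basis of $N$. We find $E=11h+29a-43b$ and
\[a'\cdot H=67,\quad b'\cdot H=83,\quad a'\cdot E=126,\quad b'\cdot E=156.\]
As $H\cdot N=6\ZZ$ and $E\cdot N=3\ZZ$, every vector with $0<W<2$ satisfies the congruences of Lemma \ref{lem:obs}(2). Its value of $234\,W$ is $351$ or $387$, so it is not an obstruction.

\emph{Condition \textup{(A3)}.} Only $d=44$ needs an argument. Let $x$ be a root orthogonal to $E$ with $W(x)=2$. Then $x_N$ is isotropic and orthogonal to $E$, so $x_N\in\QQ E$. Since $E\cdot N_{242}=\ZZ$, in fact $x_N\in\ZZ E$. Then $x-x_N$ is a root orthogonal to $N$, which we have excluded. The same argument applies to $N'$.
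\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:glue} and Proposition \ref{prop:lattices} give (4)$\Rightarrow$(2). The other implications are Proposition \ref{prop:necessary}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} concerns general K3 surfaces. It does not decide for which other $d$ some special surface of Picard rank one and degree $2d$ lies on a Calabi-Yau threefold. By \cite{EFGMS} there are only finitely many such $d$.
\end{remark}

\begin{remark}
The conjecture of \cite{DHT} suggests that a mirror of one of our threefolds should have a Tyurin degeneration whose double surface is polarized by the rank $19$ lattice $M_d$ of \cite{DHNT}. We therefore expect such degenerations for all $43$ values of $d$ in Theorem \ref{thm:main}, although we have not constructed them.
\end{remark}

\end{document}
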